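\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\D}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\wh}{\widehat}
\newcommand{\Hc}{\dot H^{-\frac12,0}}
\newcommand{\Sp}{\sideset{}{'}\sum}

\begin{document}

\title[The KP--II equation on the half--plane]{The KP--II Equation on the Upper Half--plane: Global Well--posedness at the Critical Regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

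\begin{abstract}
We consider the classical third order Kadomtsev--Petviashvili II equation on the half--plane $U=\{y>0\}$ with Dirichlet data. We prove global well--posedness for real initial data of any size in the scale invariant space $\Hc(U)$, and boundary data of any size in an almost scale invariant space. We also obtain local well--posedness in $H^{s,0}(U)$ for every $s\geq-\frac12$, scattering for small data, global solutions in $L^2(U)$, and uniqueness of distributional solutions in $C^0_tL^2\cap L^4$. The bound for large data comes from controlling the boundary flux of a family of Miura transforms.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the initial--boundary value problem for the classical KP--II equation
\begin{equation}\label{kp}
\left\{\begin{array}{l}
\D_x\big(u_t+u_{xxx}-6uu_x\big)+3u_{yy}=0,\quad x\in\R,\ y>0,\ t>0,\\
u(x,y,0)=g(x,y),\quad u(x,0,t)=h(x,t).
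\end{array}\right.
\end{equation}
Data and solutions are real valued, and $U=\R\times(0,\infty)$. We take $g$ in $H^{s,0}(U)=L^2_yH^s_x$ or in $\Hc(U)=L^2_y\dot H^{-1/2}_x$, and we measure $h$ by
\begin{equation}\label{cH}
\|h\|_{\cH^s}=\big\|\la\xi\ra^{s+\frac12}|\xi|^{-\frac34}|\tau-\xi^3|^{\frac14}\,\wh h(\xi,\tau)\big\|_{L^2_{\xi,\tau}},\qquad \cH:=\cH^{-\frac12}.
\end{equation}
This is the norm in which free waves with data in $H^{s,0}\cap\Hc$ have traces on horizontal lines. Both $\Hc(U)$ and $\cH$ are invariant under the scaling of the equation,
\begin{equation}\label{scaling}
u\mapsto K^{-2}u(K^{-1}x,K^{-2}y,K^{-3}t).
\end{equation}

On the whole plane, Bourgain \cite{B} proved that KP--II is globally well--posed in $L^2$. Takaoka and Tzvetkov \cite{TT} obtained local well--posedness in $H^{s,0}$ for $s>-\frac13$, and Hadac \cite{H} for $s>-\frac12$. Hadac, Herr and Koch \cite{HHK} reached $s=-\frac12$, with global solutions and scattering for small data in $\Hc$. For large data, Isaza and Mej\'ia \cite{IM} constructed global solutions when $s>-\frac1{14}$. Recently Chen \cite{C} proved scattering for large localized $L^2$ data by inverse scattering.

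Much less is known in the presence of a boundary. Mantzavinos and Fokas \cite{MF} developed a spectral representation for solutions on $U$. Gudkova and Habibullin \cite{GH} found explicit solutions under boundary conditions compatible with integrability. The closest work, and our starting point, is that of Erdo\u{g}an, G\"urel and Tzirakis \cite{EGT}. They constructed local solutions of the \emph{fifth} order KP--II equation in $H^s(U)$ for $0<s<\frac52$, $s\ne\frac12$. They raised three problems: well--posedness of the classical equation, uniqueness independently of the extension of the data, and global existence. We solve the first, and we settle the other two for the classical equation. We know of no earlier well--posedness theorem for \eqref{kp}.

At negative regularity the square of $u$ has to be interpreted. Below, $P_{\le n}$ truncates the $x$--frequency, and $Z^s$ is the space defined in Section~\ref{sec:notion}.

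\begin{definition}\label{def:sol}
An $H^{s,0}$ solution of \eqref{kp} on $[0,T]$ is a function $u\in C^0([0,T];H^{s,0}(U))$ which is the restriction of an element of $Z^s$, such that\\
i) the equation holds in $\mathcal D'(U\times(0,T))$, with $\D_x^2(u^2):=\lim_n\D_x^2(P_{\le n}u)^2$,\\
ii) $u(0)=g$, and $u(\cdot,y,\cdot)\to h$ in $\mathcal D'(\R\times(0,T))$ as $y\to0^+$.
\end{definition}

We write $h\in\cH^s_{loc}$ if $\chi_{[0,T]}(t)h\in\cH^s$ for all $T>0$. We begin with the local theory.

\begin{theorem}\label{thm:local}
Fix $s\ge-\frac12$, $g\in H^{s,0}(U)$ and $h\in\cH^s_{loc}$. Then \eqref{kp} has a unique $H^{s,0}$ solution on a maximal interval $[0,T^*)$, and $T^*>0$ does not depend on $s$. For $T<T^*$, the map from the data to $u\in C^0([0,T];H^{s,0}(U))$ is defined and Lipschitz near $(g,h)$. Moreover:\\
i) If also $g\in\Hc(U)$, then $u\in C^0_t\Hc\cap C^0_y\cH^s$ on $[0,T]$.\\
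ii) If $s\ge0$, then $u$ is the only distributional solution with these data in $C^0([0,T];L^2(U))\cap L^4(U\times(0,T))$.\\
iii) If $\|g\|_{\Hc}+\|\chi_{t>0}h\|_{\cH}$ is small, then $T^*=\infty$, and there is a solution $v$ of the linear equation on $\R^2$ such that $\|u(t)-v(t)\|_{\Hc(U)}\to0$ as $t\to\infty$.
\end{theorem}

Our main result is that global existence requires no smallness, even at the critical regularity.

\begin{theorem}\label{thm:global}
Fix $s\ge-\frac12$, $g\in H^{s,0}(U)\cap\Hc(U)$ and $h\in\cH^s_{loc}$. If $s\le\frac14$, assume also that $h\in L^2_{loc}([0,\infty);H^\delta_x)$ for some $\delta>0$. Then $T^*=\infty$.

In particular, for $h=0$ the problem \eqref{kp} is globally well--posed for every real $g\in\Hc(U)$.
\end{theorem}

For $s\geq0$ and smoother $h$, the low frequency condition on $g$ can be dropped. This gives the analogue of Bourgain's theorem.

\begin{theorem}\label{thm:L2}
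If $s\ge0$, $g\in H^{s,0}(U)$ and $h\in\cH^{\max(s,2)}_{loc}$, then $T^*=\infty$.
\end{theorem}

\begin{rmk}
The norm of $h$ in $L^2_{x,t}$ is also invariant under \eqref{scaling}. Thus for $s=-\frac12$ the arbitrarily small $\delta$ is the only departure from scale invariance in Theorem~\ref{thm:global}. For $s>\frac14$ the extra assumption follows from $h\in\cH^s_{loc}$. We neither assume nor propagate regularity in $y$, so no compatibility condition appears. We do not know whether large solutions scatter.
\end{rmk}

The boundary causes two difficulties. The first is that it creates resonances. The theory on $\R^2$ rests on the absence of resonant triples of waves, but on $U$ the $y$--frequencies of interacting waves need not add up to zero. We show that in a resonant triple, the wave with the largest $x$--frequency crosses the relevant layer along the boundary quickly. Kato smoothing then gives exactly the gain that a high modulation gives on $\R^2$. The nonresonant interactions are treated as in \cite{HHK}. As in \cite{BSZ,CK,EGT}, we work with an integral equation on the whole space.

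The second difficulty is the lack of a conservation law. We use the Miura transforms $m_\ka$, $\ka\in\R$, which solve a forced Burgers equation with $y$ as the evolution variable. This view of the Miura map is taken from \cite{KM,MT}, and from Pompili \cite{P}, who works at the critical regularity. The use of a family of conserved quantities to bound rough norms goes back to \cite{BK,KVZ,KT} in one dimension.

On $U$ the quantity $\|m_\ka\|_{L^2}^2$ has a boundary flux, which does not vanish even when $h=0$. Its quadratic part has the good sign for $\ka>0$ (incoming waves) and the bad sign for $\ka<0$ (outgoing waves). Its cubic part has no sign. We control the cubic part by proving that $\ka\mapsto\ka+m_\ka(x,y)$ is almost affine on all large scales, at every point $(x,y)$. We then bound the outgoing flux by the incoming one, using a parabolic equation that $m_\ka-m_{-\ka}$ satisfies on the boundary. The unknown Neumann trace of $u$ enters neither this equation nor the flux.

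The paper is arranged as follows. Section~\ref{sec:notion} introduces the spaces and the integral equation. Sections~\ref{sec:lin} and~\ref{sec:nonlin} contain the linear and nonlinear estimates, from which Theorems~\ref{thm:local} and~\ref{thm:L2} are deduced in Section~\ref{sec:lwp}. We study the Miura transforms in Section~\ref{sec:miura} and prove Theorem~\ref{thm:global} in Section~\ref{sec:gwp}. The Appendix contains two elementary lemmas.

\subsection{Notation}
The variables dual to $(x,y,t)$ are $(\xi,\eta,\tau)$, and $f(\wh\xi,y)$ is the Fourier transform in $x$ alone. We write $\la\xi\ra=(1+\xi^2)^{1/2}$ and $\|\cdot\|_p$ for the $L^p$ norm in all the variables present. The odd extension in $y$ of $f|_U$ is $f^o$. The free group is $S(t)=e^{it\omega(D)}$, where $\omega(\xi,\eta)=\xi^3-3\eta^2/\xi$.

The letters $N,M,J$ run over $2^{\mathbb Z}$. We let $P_N$ be the sharp projection onto $\frac N2<|\xi|\le N$, and $R_M$ a smooth Littlewood--Paley projection onto $|\eta|\approx M$. Finally,
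$$\|f\|_{(K)}=\big\|(K+|\xi|)^{-\frac12}f(\wh\xi,y)\big\|_{2}.$$
The scaling \eqref{scaling} turns $\|\cdot\|_{(K)}$ into $\|\cdot\|_{(1)}\approx\|\cdot\|_{H^{-1/2,0}}$. As $K\to\infty$, $\|f\|_{(K)}$ decreases to zero, uniformly on compact subsets of $H^{-\frac12,0}$.

\section{Notion of a solution}\label{sec:notion}

The norm \eqref{cH} is a weighted $L^2_\xi\dot H^{1/4}_t$ norm of $e^{-it\xi^3}h(\wh\xi,t)$. Characteristic functions of intervals are uniformly bounded multipliers on $\dot H^{1/4}(\R)$, so we may set $\|h\|_{\cH^s(I)}=\|\chi_Ih\|_{\cH^s}$. By density, for fixed $h\in\cH^s$ this tends to zero uniformly as $|I|\to0$. Since $\dot H^{1/4}\subset L^4$,
\begin{equation}\label{cHL2}
\big\|\la\xi\ra^{s+\frac12}|\xi|^{-\frac34}h(\wh\xi,t)\big\|_{L^2(\R\times I)}\les|I|^{\frac14}\|h\|_{\cH^s}.
\end{equation}

For a right continuous $u:\R\to L^2(\R^2)$, put $v(t)=S(-t)u(t)$ and
$$\|u\|_V^2=\sup_t\|v(t)\|_2^2+\sup_{t_0<\dots<t_n}\sum_j\|v(t_{j+1})-v(t_j)\|_2^2.$$
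Let $Q_{<L}$ be a smooth cutoff to $|\tau-\omega|\le L$, with symbol equal to $1$ for $|\tau-\omega|\le L/2$, and let $Q_{\ge L}=1-Q_{<L}$. We use the following facts from \cite[Section 2]{HHK}. The operators $Q_{<L}$ are uniformly bounded on $V$, and
\begin{gather}
\|Q_{\ge L}u\|_2\les L^{-\frac12}\|u\|_V,\qquad \|u\|_4\les\|u\|_V,\label{V1}\\
\|P_{N_1}u\,P_{N}v\|_2\les(N_1/N)^{\frac13}\|u\|_V\|v\|_V,\qquad N_1\les N.\label{V2}
\end{gather}
(There \eqref{V2} is proved with the exponent $\frac12$ and a logarithmic loss.)

We add a Kato smoothing component to this norm. For $u=P_Nu$ let
$$\|u\|_Y^2=\sum_M\Big(\|R_Mu\|_V^2+\frac MN\|R_Mu\|_{L^\infty_yL^2_{x,t}}^2\Big),$$
and define Banach spaces $X^s\subset Z^s$ by
\begin{gather*}
\|u\|_{X^s}^2=\sum_NN^{-1}\la N\ra^{2s+1}\|P_Nu\|_Y^2,\\
\|u\|_{Z^s}=\inf_{\phi=P_{\le1}\phi}\big(\|\phi\|_2+\|u-S(t)\phi\|_{X^s}\big).
\end{gather*}
We drop the superscript when $s=-\frac12$. Note that $\|u\|_V\les\|u\|_Y$. Complex conjugation, reflection in $y$, bounded multipliers in $\xi$, and multiplication by $\chi_{[t_1,t_2)}(t)$ are bounded on $Y$. Also $P_{\le n}u\to u$ in $X^s$ and in $Z^s$.

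We next solve the linear problem. Put $\zeta=|\xi(\tau-\xi^3)/3|^{1/2}$, and define $\mathcal Ph$ on $\R^3$ by
$$\mathcal Ph(\wh\xi,y,\wh\tau)=\wh h(\xi,\tau)\cdot\begin{cases}\cos(\zeta y),&\xi(\tau-\xi^3)<0,\\ e^{-\zeta|y|},&\xi(\tau-\xi^3)>0.\end{cases}$$
It solves the linear equation for $y>0$ and equals $h$ at $y=0$. Hence the linear problem with data $(g,h)$ is solved by
$$W(g,h)=\mathcal Ph+S(t)\big(g-\mathcal Ph|_{t=0}\big)^o.$$

\begin{lemma}\label{lem:linuniq}
If $w\in C^0([0,T];H^{-1,0}(U))$ solves the linear equation in $U\times(0,T)$ with zero initial and boundary data, then $w=0$.
\end{lemma}
\begin{proof}
Let $\varphi(x,t)$ be a test function. By the equation, $y\mapsto\la w(y),\varphi\ra$ belongs to $H^2(\R^+)$, and it vanishes at $0$. Its odd extension is therefore in $H^2(\R)$. Thus $w^o$ solves the linear equation on $\R^2\times(0,T)$, and the Fourier transform gives $w^o(t)=S(t)w^o(0)=0$.
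\end{proof}

Let $\cI F(t)=\int_0^t\chi_{[0,T]}(t')S(t-t')F(t')\,dt'$. The integral equation that we will solve is
\begin{equation}\label{duhamel}
u=W(g,\chi_{[0,T]}h)+B(u,u),\qquad B(u,v)=3\,\cI\,\D_x(uv)^o.
\end{equation}
Its right hand side depends only on the restriction of $u$ to $U\times[0,T]$. This will give uniqueness.

\section{A priori linear estimates}\label{sec:lin}

The change of variable $\tau=\omega(\xi,\eta)$ and Plancherel's theorem give the Kato smoothing estimate, cf.\ \cite{KPV},
\begin{equation}\label{kato}
\|S(t)P_NR_M\phi\|_{L^\infty_yL^2_{x,t}}\les(N/M)^{\frac12}\|\phi\|_2.
\end{equation}
Hence $\|S(t)P_N\phi\|_Y\les\|\phi\|_2$.

\begin{lemma}\label{lem:emb}
If $u=P_Nu$ and $v=S(-t)u\in H^1(\R;L^2)$, then $\|u\|_Y^2\les\|v\|_2\|v_t\|_2$.
\end{lemma}
\begin{proof}
By the Cauchy--Schwarz inequality it suffices to treat one piece $R_Mu$. We have $\sup_t\|v(t)\|_2^2\les\|v\|_2\|v_t\|_2$ and, for $I=[t_1,t_2]$,
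$$\|v(t_2)-v(t_1)\|_2^2\les\|v\|_{L^2(I;L^2)}\|v_t\|_{L^2(I;L^2)}.$$
This bounds the $V$ norm. For the other norm, write $u=c\int e^{it\sigma}S(t)v(\wh\sigma)\,d\sigma$. Then use \eqref{kato} and $\int\|v(\wh\sigma)\|_2\,d\sigma\les\|v\|_2^{1/2}\|v_t\|_2^{1/2}$.
\end{proof}

Let $\Pi_J$ be the sharp projection onto $\frac J2<\zeta\le J$. Then
$$\|h\|_{\cH^s}^2\approx\sum_NN^{-1}\la N\ra^{2s+1}\sum_J\frac JN\|\Pi_JP_Nh\|_2^2.$$

\begin{prop}\label{prop:trace}
The space $X^s$ embeds continuously into $C^0_y\cH^s$.
\end{prop}
\begin{proof}
Let $u=P_Nu$. We claim that for every $y$
$$(J/N)^{\frac12}\|\Pi_JR_Mu(y)\|_{L^2_{x,t}}\les\min(J/M,M/J)^{\frac12}\|R_Mu\|_Y.$$
For $J\les M$ this follows from the definition of $Y$. For $J\gg M$ we have $|\tau-\omega|\approx J^2/N$, and we use Bernstein's inequality in $y$ and \eqref{V1}. By Schur's test, $\sum_MR_Mu(y)$ converges in $\cH^s$ uniformly in $y$, with the required bound. Each term is continuous in $y$.
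\end{proof}

\begin{prop}\label{prop:W}
The function $W(g,h)$ is continuous in time with values in $H^{s,0}$, and
\begin{gather*}
\|W(g,h)\|_{Z^s}\les\|g\|_{H^{s,0}}+\|h\|_{\cH^s},\\
\|W(g,h)\|_{X^s}\les\|g\|_{H^{s,0}\cap\Hc}+\|h\|_{\cH^s}.
\end{gather*}
\end{prop}
\begin{proof}
It suffices to bound $\mathcal Ph$ in $X^s$. The part with $\xi(\tau-\xi^3)<0$ is the free wave with data $\wh\phi=c|\eta/\xi|\,\wh h(\xi,\omega(\xi,\eta))$. A change of variable gives $\|\la\xi\ra^{s+\frac12}|\xi|^{-\frac12}\wh\phi\|_2\les\|h\|_{\cH^s}$.

For the other part, let $h=\Pi_JP_Nh$. The Fourier transform of $\mathcal Ph$ is $2\zeta(\zeta^2+\eta^2)^{-1}\wh h$, and $\tau-\omega=3(\zeta^2+\eta^2)/\xi$. So $v=S(-t)R_M\mathcal Ph$ satisfies
$$\|v\|_2\les\frac{M^{1/2}J}{J^2+M^2}\|h\|_2,\qquad\|v_t\|_2\les\frac{M^{1/2}J}N\|h\|_2.$$
By Lemma~\ref{lem:emb}, $\|R_M\mathcal Ph\|_Y\les\min(J/M,M/J)^{\frac12}(J/N)^{\frac12}\|h\|_2$. We sum by Schur's test. All the pieces are continuous in time.
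\end{proof}

\begin{prop}\label{prop:duh}
For $F=P_NF\in L^1([0,T];L^2)$,
$$\|\cI F\|_Y\les\sup\Big\{\Big|\int Fw\Big|:\ w=\chi_{[0,T)}P_Nw,\ \|w\|_Y\le1\Big\}.$$
\end{prop}
\begin{proof}
The norm $\|R_M\cI F\|_V$ is controlled by pairing $F$ with the functions
$$w_M=\sum_j\chi_{[t_j,t_{j+1})}S(t)P_NR_M\phi_j,\qquad\sum_j\|\phi_j\|_2^2\le1.$$
The norm $(M/N)^{\frac12}\|R_M\cI F\|_{L^\infty_yL^2_{x,t}}$ is controlled by pairing $F$ with
$$w_M=(M/N)^{\frac12}\int_t^\infty S(t-t')P_NR_Mf(t')\,dt',\qquad\|f\|_{L^1_yL^2_{x,t}}\le1.$$
By $\ell^2$ duality in $M$, it suffices to check that $\|w_M\|_Y\les1$. In the first case this follows from \eqref{kato}.

In the second case the $V$ norm is bounded by the dual of \eqref{kato}, because $\sum_j\|\chi_{[t_j,t_{j+1})}f\|_{L^1_yL^2_{x,t}}^2\le1$ by Minkowski's inequality. After a Fourier transform in $(x,t)$, the bound for the smoothing norm reduces to
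$$\sup_{y\in\R,\ z\in\mathbb C\setminus\R}\Big|\int\frac{\psi(\eta/M)e^{i\eta y}}{\eta^2-z}\,d\eta\Big|\les\frac1M,\qquad\psi\in C_c^\infty(\R\setminus\{0\}).$$
This is clear if $|z|\ll M^2$. Otherwise it holds because the inverse Fourier transform of $(\eta^2-z)^{-1}$ is $O(|z|^{-1/2})$.
\end{proof}

\section{Nonlinear estimates}\label{sec:nonlin}

Let $\cN(u,v,w)=\int_{y>0}uvw\,dx\,dy\,dt$.

\begin{prop}\label{prop:tri}
Let $N_2\approx N_3\approx N$, and let $v=P_{N_2}v$ and $w=P_{N_3}w$ vanish for $t\notin[0,T)$. Then, uniformly in $T$,
$$\Big|\sum_{N_1\les N}\cN(P_{N_1}u,v,w)\Big|\les N^{-1}\|u\|_X\|v\|_Y\|w\|_Y.$$
If $T\le1$, then $\|u\|_X$ can be replaced by $\|u\|_Z$.
\end{prop}
\begin{proof}
Normalize $\|v\|_Y=\|w\|_Y=1$ and write $u_{N_1}=P_{N_1}u$. For each $N_1$ let $L=cN_1N^2$ with a small $c>0$, and split each factor using $Q_{<L}+Q_{\ge L}=1$. The first two cases are as in \cite{HHK}.

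\noindent\textsc{Case 1:} The terms $\cN(Q_{\ge L}u_{N_1},v,w)$.

By orthogonality and \eqref{V1}, $\|\sum_{N_1}Q_{\ge L}u_{N_1}\|_2\les N^{-1}\|u\|_X$. We place $v$ and $w$ in $L^4$.

\noindent\textsc{Case 2:} The factor $u_{N_1}$ has low modulation, and $v$ or $w$ has high modulation.

We place the factor with high modulation in $L^2$ and apply \eqref{V2} to the other two. This gives the bound
\begin{equation}\label{gain}
L^{-\frac12}(N_1/N)^{\frac13}\|u_{N_1}\|_Y,
\end{equation}
whose sum over $N_1\les N$ is $\les N^{-1}\|u\|_X$.

\noindent\textsc{Case 3:} All three factors have low modulation.

We prove \eqref{gain} again. Split the factors according to the sign of $\xi$. Relabel them as $Q_{<L}f_1$, $Q_{<L}f_2$, $Q_{<L}f_3$, so that the sign of $\xi_3$ is opposite to that of $\xi_1$ and $\xi_2$. The $\xi_j$ add up to zero, and so do the $\tau_j$. Thus $|\xi_3|=|\xi_1|+|\xi_2|\approx N$ and $|\sum\omega(\xi_j,\eta_j)|\le3L$. Since $\sum\xi_j^3=3\xi_1\xi_2\xi_3$, we get
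$$\frac{\eta_3^2}{|\xi_3|}\ge|\xi_1\xi_2\xi_3|-L+\frac{\eta_1^2}{|\xi_1|}+\frac{\eta_2^2}{|\xi_2|}\ge|\xi_1\xi_2\xi_3|-L+\frac{(\eta_1+\eta_2)^2}{|\xi_3|}.$$
As $c$ is small, $\eta_3^2-(\eta_1+\eta_2)^2\gg LN$. If $|\eta_3|\approx M$, it follows that
\begin{equation}\label{res}
M^2\gg LN,\qquad|\eta_1+\eta_2+\eta_3|\gg LN/M.
\end{equation}

Let $a_M(y)$ be $\chi_{y>0}$ minus its smooth projection onto frequencies $\le LN/M$. Then $|a_M(y)|\les\la yLN/M\ra^{-2}$. By \eqref{res}, the term under consideration equals
$$\int_{\R^3}Q_{<L}f_1\,Q_{<L}f_2\,G,\qquad G=\sum_{M^2\gg LN}a_M(y)\,R_MQ_{<L}f_3.$$
Multiplication by $a_M$ does not change the support in $(\xi,\tau)$. The $M$th summand of $G$ is therefore supported where $|\tau-\xi^3|\approx M^2/N$, and the summands are almost orthogonal. Writing $Q_{<L}=1-Q_{\ge L}$, we obtain
$$\|G\|_2^2\les\sum_M\Big(\frac M{LN}\|R_Mf_3\|_{L^\infty_yL^2_{x,t}}^2+\|R_MQ_{\ge L}f_3\|_2^2\Big)\les L^{-1}\|f_3\|_Y^2.$$
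Either $u_{N_1}$ gives rise to $f_1$ or $f_2$, or else $N_1\approx N$. In both cases \eqref{V2} yields \eqref{gain}.

It remains to consider $T\le1$ and $u=S(t)\phi$ with $\|\phi\|_2=1$. Now Case 1 does not occur, and the sum of \eqref{gain} over $N_1\ge N^{-2}$ is $\les N^{-1}$. For $N_1<N^{-2}$ we use
$$|\cN(u_{N_1},v,w)|\le\|u_{N_1}v\|_2\|w\|_2\les(N_1/N)^{\frac13},$$
which also sums to $O(N^{-1})$.
\end{proof}

\begin{theorem}\label{thm:bil}
Fix $s\ge-\frac12$ and $T\le1$. The map $B$ extends continuously from functions of bounded $x$--frequency to $Z^s\times Z^s$, and
$$\|B(u,v)\|_{X^s}\les\|u\|_{Z^s}\|v\|_Z+\|u\|_Z\|v\|_{Z^s}.$$
Moreover, $\|B(u,v)\|_X\les\|u\|_X\|v\|_X$ uniformly in $T\in(0,\infty)$.
\end{theorem}
\begin{proof}
We have $\int f^ow=\int_{y>0}f\cdot(w(y)-w(-y))$. By Proposition~\ref{prop:duh}, it therefore suffices to bound $\cN(u,v,w)$ when $w$ vanishes for $t\notin[0,T)$ and
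$$\|P_Nw\|_Y\le N^{\frac12}\la N\ra^{s+\frac12}c_N,\qquad\sum c_N^2\le1.$$
We may multiply the other factors by $\chi_{[0,T)}$ when needed.

By Proposition~\ref{prop:tri}, the product $P_{\le N/8}u\,P_Nv$ contributes
$$\les\|u\|_Z\,N^{-\frac12}\la N\ra^{s+\frac12}\|P_Nv\|_Y\sum_{N'\approx N}c_{N'}.$$
The same holds with $u$ and $v$ exchanged. For $P_Nu\,P_{N'}v$ with $N\approx N'$ we use $w$ as the low frequency factor. Since $\|P_{\les N}w\|_X\les\la N\ra^{s+\frac12}$, the contribution is
$$\les N^{-1}\la N\ra^{s+\frac12}\|P_Nu\|_Y\|P_{N'}v\|_Y.$$
With $X$ in place of $Z$ and $s=-\frac12$, summing over all frequencies gives the second claim.

For the first claim we sum only the terms in which the larger input frequency exceeds $8$. The high frequency factors then have frequency above $1$, where the norms of $X^s$ and $Z^s$ agree. What remains is at most $\|P_{\le8}u\|_4\|P_{\le8}v\|_4\|P_{\le16}w\|_2\les\|u\|_Z\|v\|_Z$.
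\end{proof}

\section{Local well--posedness and uniqueness}\label{sec:lwp}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
As sets, $X^s$ and $Z^s$ are invariant under \eqref{scaling} for dyadic $K$. For $u\in Z$, the function $B(u,u)$ is the limit in $X$ of $B(P_{\le n}u,P_{\le n}u)$. Hence the limit in Definition~\ref{def:sol} exists, and $B(u,u)$ is continuous in time. Being odd in $y$, it has zero trace by Proposition~\ref{prop:trace}. By Lemma~\ref{lem:linuniq}, $u$ is a solution if and only if \eqref{duhamel} holds on $U\times[0,T]$.

\emph{Existence.} There is $\eps_0=\eps_0(s)>0$ such that an $H^{s,0}$ solution exists on $[0,T]$ whenever
\begin{equation}\label{crit}
\|g\|_{(K)}+\|h\|_{\cH([0,T])}\le\eps_0,\qquad T\le K^{-3},\qquad K\in2^{\mathbb Z}.
\end{equation}
Indeed, by scaling let $K=1$. By Proposition~\ref{prop:W} and Theorem~\ref{thm:bil}, the Picard iterates for \eqref{duhamel} are $O(\eps_0)$ in $Z$. They converge in $Z^s$ to a limit that is locally Lipschitz in the data. Condition \eqref{crit} holds for large $K$ and small $T$. If $g\in\Hc$, then $u\in X^s$, which gives i).

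\emph{Uniqueness.} Let $u\in Z$ and $u'=u-S(t)u(0)\in X$. Then $\|\chi_{[0,T)}u'\|_X\to0$ as $T\to0$. By dominated convergence it suffices to check this for each $P_NR_Mu'$. The smoothing norm tends to zero by Bernstein's inequality. If the variation did not, right continuity at $0$ would produce infinitely many disjoint intervals, each carrying a fixed amount of variation.

Let $u_1,u_2$ be two solutions with the same data. After rescaling and shrinking $T$, the last paragraph shows that both have extensions that are small in $Z$. On $U\times[0,T)$ we have $u_1-u_2=B(u_1+u_2,u_1-u_2)$. Taking the infimum over extensions in Theorem~\ref{thm:bil} gives $u_1=u_2$ there. By continuity they agree on their whole common interval.

\emph{Continuation.} Solutions on adjacent intervals can be joined. Indeed, by \eqref{duhamel} both differ from the same free wave $S(t)P_{\le1}g^o$ by elements of $X^s$. If $u$ is an $H^{-\frac12,0}$ solution on $[0,T]$, its trajectory is compact. Thus \eqref{crit} holds at all starting times with one $K$ and one time step. This shows that $T^*$ does not depend on $s$, and gives the Lipschitz dependence. Similarly,
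\begin{equation}\label{blow}
T^*<\infty\ \Longrightarrow\ \liminf_{t\to T^*}\|u(t)\|_{(K)}\ge\eps_0(-\tfrac12)\quad\text{for every }K.
\end{equation}

\emph{Proof of ii).} By \eqref{V1}, $Z^0\subset L^4$. Conversely, let $u\in C^0_tL^2\cap L^4$ be a distributional solution. By Lemma~\ref{lem:linuniq}, the function $w=(u-W(g,\chi_{[0,T]}h))^o\in C^0_tL^2$ equals $3\cI\D_x(u^2)^o$ on $[0,T]$. Extend $S(-t)w$ by reflection about $t=T$, and by zero outside $[0,2T]$. Lemma~\ref{lem:emb} gives
$$\|w\|_X^2\les\sum_NN^{-1}\|P_Nw\|_2\cdot N\|P_N(u^2)\|_2\les\|w\|_2\|u\|_4^2<\infty.$$
So $u$ is an $H^{-\frac12,0}$ solution, and these are unique.

\emph{Proof of iii).} We iterate in $X$ with the linear part $W(g,\chi_{t>0}h)$. The bounds are uniform in $T$, so we get a global solution with $\chi_{t\ge0}u\in X$. Each $S(-t)P_Nu(t)$ has finite quadratic variation, and hence a limit as $t\to\infty$. Thus $S(-t)u(t)$ converges in $\Hc(\R^2)$.
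\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:L2}]
Suppose $T^*<\infty$, and let $z=W(0,\chi_{[0,T^*]}h)\in X^2$. For fixed $\xi$, the Strichartz estimate for the Schr\"odinger equation on $\R$ bounds $S(t)$ from $L^2_y$ to $L^4_tL^\infty_y$ with norm $\les|\xi|^{1/4}$. Integrating in $\xi$ and using the embedding $V^2\subset U^4$ of \cite{HHK}, we get $\|P_Nz\|_{L^4_tL^\infty_{x,y}}\les N^{3/4}\|P_Nz\|_V$. Hence $z_x\in L^4_tL^\infty_{x,y}$.

If $g\in H^{2,0}$, then $uu_x\in L^2$, and $w=u-z$ satisfies $w^o=S(t)g^o+B(u,u)$. Therefore
$$\frac d{dt}\|w\|_{L^2(U)}^2=6\int_Uw\,\D_x(w+z)^2=6\int_U\big(z_xw^2+2zz_xw\big).$$
Gronwall's inequality bounds $\|u(t)\|_2$ in terms of $\|g\|_2$, $T^*$ and $\|z\|_{X^2}$. By continuous dependence the bound extends to $g\in L^2$. Since $\|u\|_{(K)}\les K^{-1/2}\|u\|_2$, this contradicts \eqref{blow}.
\end{proof}

\section{The Miura transforms}\label{sec:miura}

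We call a real function on $U$ \emph{regular} if it lies in $\Hc\cap H^{k,0}$ for all $k$. A solution is regular if $g$ is regular and $h\in\cH^k_{loc}$ for all $k$. For $\ka\in\R$, the Miura transform $m=m_\ka[f]$ is the solution of
\begin{equation}\label{miura}
m_y+m_{xx}+2\ka m_x+(m^2)_x=f_x\ \text{ in }U,\qquad m\to0\ \text{ as }y\to\infty.
\end{equation}
We put $p_\ka=\ka+m_\ka$. All the $p_\ka$ solve the same equation $p_y+p_{xx}+(p^2)_x=f_x$. In integral form, \eqref{miura} reads $m=\Gamma_\ka(f-m^2)$, where
$$\Gamma_\ka f(y)=-\int_y^\infty e^{(y'-y)(\D_x^2+2\ka\D_x)}\D_xf(y')\,dy'.$$

Let $E$ be the space of continuous $m:[0,\infty)\to L^2_x$ that vanish at infinity and have finite norm $\|m\|_E=\sup_y\|m\|_{L^2_x}+\|m_x\|_2$. By the Gagliardo--Nirenberg inequality, $\|m\|_6\les\|m\|_E$. Uniformly in $\ka$,
\begin{align}
\|\Gamma_\ka f\|_E&\les\|f\|_2,\label{G1}\\
\|\Gamma_\ka f\|_3+\||D_x|^{\frac12}\Gamma_\ka f\|_2&\les\|f\|_{\Hc+L^{3/2}},\label{G2}\\
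\|\Gamma_\ka f\|_2+\sup_y\|\Gamma_\ka f\|_{\dot H^{-1}_x}&\les\|f\|_{\dot H^{-1,0}+L^{6/5}}.\label{G3}
\end{align}
Indeed, \eqref{G1} is the energy inequality. It implies the bounds by Sobolev norms in \eqref{G2} and \eqref{G3}, because $L^\infty\dot H^{-1/2}\cap L^2\dot H^{1/2}\subset L^3\dot H^{1/6}\subset L^3$. The bound from $L^{3/2}$ to $L^3$ follows from $\|\D_xe^{y\D_x^2}\|_{L^{3/2}\to L^3}\les y^{-2/3}$ and fractional integration in $y$. The remaining bounds follow by duality.

\begin{lemma}\label{lem:exist}
For real $f\in L^2\cap\Hc(U)$, equation \eqref{miura} has a unique solution in $E\cap L^3$, and it depends smoothly on $f$. If $f$ is regular, then all $x$--derivatives of $m_\ka$ lie in $E\cap L^3$, and $\sup_\ka\|m_\ka\|_\infty$ is bounded in terms of $\|f\|_{H^{1,0}}$. If $\|\Gamma_\ka f\|_3$ is small, then $\|m_\ka\|_q\le2\|\Gamma_\ka f\|_q$ for $q=2,3$.
\end{lemma}
\begin{proof}
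By \eqref{G1}--\eqref{G3}, the operator $v\mapsto\Gamma_\ka(bv)$ has norm $\les\|b\|_3$ on each of $E$, $L^3$ and $L^2$. Divide $\R^+$ into finitely many intervals on which $b$ is small in $L^3$, and solve on them in turn. This shows that
\begin{equation}\label{volterra}
1+\Gamma_\ka(b\,\cdot)\ \text{ is invertible on }E\text{ and on }L^3,
\end{equation}
with bounds depending only on $\|b\|_3$. Uniqueness in $L^3$ follows. When $\|\Gamma_\ka f\|_3$ is small, a contraction gives a small solution in $L^3$. The Neumann series for $m=(1+\Gamma_\ka(m\,\cdot))^{-1}\Gamma_\ka f$ then gives $m\in E$ and the last claim.

For general $f$, this argument applies on $\{y>y_0\}$ for large $y_0$. Burgers' equation is locally well--posed in $L^2_x$, and the energy inequality gives $\|m\|_E\les\|f\|_2$. So the solution continues down to $y=0$.

Smooth dependence follows from \eqref{volterra} and the implicit function theorem. The map $f\mapsto m$ commutes with translations in $x$ and forward translations in $y$. Hence $m$ inherits from $f$ any number of derivatives in these variables. Finally, $\|mm_x\|_2^2\les\|m\|_E^3\|m_x\|_E$, so \eqref{G1} gives $\|m_x\|_E\les\|f_x\|_2+\|f\|_2^3$. This bounds $\|m\|_\infty$.
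\end{proof}

The next proposition is the source of our control of the nonlinear terms on the boundary.

\begin{prop}\label{prop:qs}
Let $f$ be regular with $\|f\|_{(K)}\le\eps$, where $\eps$ is small. Let $\ka_1<\ka_2<\ka_3$ have gaps that are at least $K$ and whose ratio lies in $[\frac14,4]$. Then at every point of $\overline U$,
\begin{equation}\label{qs}
\frac{p_{\ka_2}-p_{\ka_1}}{\ka_2-\ka_1}=(1+O(\eps))\,\frac{p_{\ka_3}-p_{\ka_2}}{\ka_3-\ka_2}>0.
\end{equation}
\end{prop}
\begin{proof}
We increase $K$ to the smaller gap and rescale so that $K=1$. We first show that
\begin{equation}\label{diff}
\|\D_xm_\ka\|_{(1)}\les\eps,\qquad\sup_y\|m_\ka-m_{\ka'}\|_{L^2_x}\les\eps\quad\text{for }|\ka-\ka'|\le5.
\end{equation}
Let $n_\ka=m_\ka[P_{>1}f]$. By Lemma~\ref{lem:exist}, \eqref{G2} and \eqref{G3},
$$\|n_\ka\|_3+\|n_\ka\|_2+\||D_x|^{\frac12}n_\ka\|_2\les\eps.$$
The remainder $l=m_\ka-n_\ka$ satisfies
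$$l_y+l_{xx}+2\ka l_x+(l^2+2n_\ka l)_x=\D_xP_{\le1}f.$$
The energy inequality gives $\|l\|_E\les\eps+\|n_\ka\|_3\|l\|_6$, so $\|l\|_E\les\eps$. The difference $d=n_\ka-n_{\ka'}$ satisfies
$$d=-\Gamma_\ka\big((n_\ka+n_{\ka'})d+2(\ka-\ka')n_{\ka'}\big),$$
so $\|d\|_E\les\eps$ as well. This proves \eqref{diff}.

Write $m_j=m_{\ka_j}$ and $p_j=p_{\ka_j}$. For $j=1,3$ let $\rho_j=(p_j-p_2)/(\ka_j-\ka_2)$. Then
$$\D_y\rho_j+\D_x^2\rho_j+\D_x\big((p_j+p_2)\rho_j\big)=0,$$
and $\rho_j\to1$ uniformly as $y\to\infty$. The coefficients are bounded, so $\inf\rho_j>0$ by the maximum principle. The function $q=\D_x\log\rho_j\in E\cap L^3$ satisfies
$$q_y+q_{xx}+\big(q^2+(p_j+p_2)q\big)_x+(p_j+p_2)_{xx}=0,\qquad(p_j-p_2)q=(p_j-p_2)_x.$$
Adding the equation for $p_j$, we find the Darboux relation
$$m_j+\D_x\log\rho_j=m_{\ka_j}[\tilde f]=:\tilde m_j,\qquad\tilde f=f-2\D_xm_2.$$

The function $\tilde f$ is regular by Lemma~\ref{lem:exist} and \eqref{G2}, and $\|\tilde f\|_{(1)}\les\eps$ by \eqref{diff}. So \eqref{diff} applies to $\tilde f$ too. For each $y$ we conclude that
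$$\|\D_x\log(\rho_1/\rho_3)\|_{L^2_x}\le\|\tilde m_1-\tilde m_3\|_{L^2_x}+\|m_1-m_3\|_{L^2_x}\les\eps.$$
Also $\|\rho_j-1\|_{L^2_x}\les\eps$. Thus every unit interval contains a point where both $\rho_j$ are $1+O(\eps)$. Hence $|\log(\rho_1/\rho_3)|\les\eps$ everywhere.
\end{proof}

For $\ka>0$ we define
$$r_\ka=(m_\ka-m_{-\ka})|_{y=0},\qquad e(\ka;f)=\|m_\ka\|_{L^2(U)}^2+\|m_{-\ka}\|_{L^2(U)}^2+\|r_\ka\|_{\dot H^{-1}(\R)}^2.$$
The next two lemmas compare $e$ with the norms of $f$.

\begin{lemma}\label{lem:tail}
As $K\to\infty$, $\int_K^\infty e(\ka;f)\,d\ka\to0$ uniformly for regular $f$ in any compact subset of $\Hc(U)$.
\end{lemma}
\begin{proof}
If $f(\wh\xi,y)\in C_c^\infty(\{\xi\ne0,\ y>0\})$, an integration by parts in $y'$ shows that $\|\Gamma_\ka f\|_3\to0$ as $|\ka|\to\infty$. By \eqref{G2} and density, this holds uniformly on compact subsets of $\Hc$. For large $\ka$, Lemma~\ref{lem:exist} and \eqref{G3} then give
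$$e(\ka;f)\les\sum_\pm\big(\|\Gamma_{\pm\ka}f\|_2^2+\|\Gamma_{\pm\ka}f|_{y=0}\|_{\dot H^{-1}}^2\big).$$
By Plancherel's theorem in $\ka$,
$$\int_\R|\Gamma_\ka f(\wh\xi,y)|^2d\ka=\pi|\xi|\int_y^\infty e^{-2\xi^2(y'-y)}|f(\wh\xi,y')|^2dy'.$$
So the integral in $\ka$ of the above bound for $e$ is $\les\|f\|_{\Hc}^2$. As $\Gamma_\ka$ is linear, its tails are uniformly small on compact sets.
\end{proof}

\begin{lemma}\label{lem:coer}
Let $f$ be regular, $\ka_0\in[K,2K]$, and $\mathcal A=K\sum_{j\ge0}e(\ka_0+jK;f)$. Then $\|f\|_{(K)}^2\les\mathcal A+\mathcal A^2$.
\end{lemma}
\begin{proof}
By scaling let $K=1$. Given $\ka>0$, set $n=m_\ka$ for $y>0$ and $n(x,y)=m_{-\ka}(x,-y)$ for $y<0$. Then on $\R^2$
\begin{equation}\label{oddM}
\D_xf^o=n_y+2\ka n_x+\operatorname{sgn}(y)\big(n_{xx}+(n^2)_x\big)-r_\ka(x)\delta_0(y).
\end{equation}
Let $A_1=\{|\xi|\le1\}$, and $A_N=\{\frac N2<|\xi|\le N\}$ for $N\ge2$. Write $e(j)=e(\ka_0+j;f)=\sum_{N\ge1}e_N(j)$, where $e_N$ is the contribution of $\xi\in A_N$.

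For a dyadic interval $I\subset[0,\infty)$ of length $N\ge1$, let
$$\Omega_I=\{(\xi,\eta):\ \xi\in A_N,\ -\eta/(2\xi)\in I\}.$$
These sets cover $\{\eta/\xi\le0\}$, which suffices because $f^o$ is odd. We have $|\Omega_I|\les N^3$, and the sections of $\Omega_I$ at fixed $\xi$ have length $\les N^2$. If $j\in I$ and $\ka=\ka_0+j$, then $|\eta/\xi+2\ka|\les N$ on $\Omega_I$. We bound the Fourier transform of $\operatorname{sgn}(y)n^2$ by $\|n\|_2^2$, and obtain from \eqref{oddM}
$$N^{-1}\|\wh{f^o}\|_{L^2(\Omega_I)}^2\les Ne_N(j)+N^2e(j)^2,\qquad j\in I\cap\mathbb Z.$$

Choose $j$ so that both $e_N(j)$ and $e(j)^{1/2}$ are at most three times their averages over $I\cap\mathbb Z$. The first terms then sum over $I$ to $O(\mathcal A)$. Let $\mathcal M$ be the discrete maximal function of $e^{1/2}$. The average of $e^{1/2}$ over $I$ is at most $(\mathcal A/N)^{1/2}$, and also at most $\mathcal M(k)$ for each $k\in I$. So the second terms sum to
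$$\les\sum_k\sum_NN\min\big(\mathcal A^2N^{-2},\mathcal M(k)^4\big)\les\mathcal A\sum_k\mathcal M(k)^2\les\mathcal A^2.$$
\end{proof}

We now let $f$ evolve by the equation.

\begin{prop}\label{prop:flux}
Let $u$ be a regular solution on $[0,T]$, and let $m=m_\ka[u(t)]$. If $m(0)\in L^2(U)$, then
\begin{equation}\label{flux}
\|m(T)\|_{L^2(U)}^2+2\int_0^T\!\!\int_\R\big(6\ka m^2+2m^3-3hm\big)\big|_{y=0}\,dx\,dt=\|m(0)\|_{L^2(U)}^2.
\end{equation}
Moreover, on $\{y=0\}$ the distribution
\begin{multline}\label{bdry}
\mathcal V=m_t+\D_x\big(4m_{xx}+12\ka m_x+6(m^2)_x\\+12\ka^2m+12\ka m^2+4m^3-6\ka h-6hm\big)
\end{multline}
is the same for all $\ka\in\R$.
\end{prop}
\begin{proof}
First let $u$ be any smooth function of $t$ all of whose derivatives take values in $L^2\cap\Hc(U)$. With $p=\ka+m$, the function
$$\mathcal R=p_t+\D_x\big(4p_{xx}+12pp_x+4p^3-6up-3u_x\big)+3u_y$$
lies in $E$ by Lemma~\ref{lem:exist}. A computation using \eqref{miura} gives
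\begin{equation}\label{lax}
\mathcal R_y+\mathcal R_{xx}+2(p\mathcal R)_x=\D_x(u_t+u_{xxx}-6uu_x)+3u_{yy}.
\end{equation}
This is the usual Lax pair $\D_y+\D_x^2-u$, $\D_t+4\D_x^3-6u\D_x-3u_x+3\D_x^{-1}u_y$, written for $p=\psi_x/\psi$. Integrating by parts and using \eqref{miura} twice, we also get
\begin{align*}
\int m(m_t-\mathcal R)\,dx&=12\int p\,m_x(m_x-u)\,dx-3\D_y\int mu\,dx\\
&=\D_y\int\big(6\ka m^2+2m^3-3mu\big)\,dx.
\end{align*}

Now let $u$ be a regular solution. We apply these identities to its mollifications $u^n$ in $(y,t)$, taken one--sided so that they are defined on $\overline U\times[0,T']$, $T'<T$. The right hand side of \eqref{lax} is then $\D_xF_n$, where $F_n=3\D_x\big((u^2)^n-(u^n)^2\big)$. Since $u,u_x\in L^4$, we have $F_n\to0$ in $L^2$. By \eqref{G1} and \eqref{volterra}, $\mathcal R^n\to0$ in $L^2_tE$.

By Lemma~\ref{lem:exist}, $m^n$ and its $x$--derivatives converge in $C^0_tE$. By Proposition~\ref{prop:trace} and \eqref{cHL2}, $u$ is a bounded continuous function of $y\ge0$ with values in $L^2(\R\times(0,T))$. Integrate the last identity over $0<y<y_0$ and $0<t<T'$. Letting $n\to\infty$, $T'\to T$ and $y_0\to\infty$ in turn gives \eqref{flux}.

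Finally, subtract the functions $\mathcal R^n$ for two values of $\ka$. The terms $3u^n_y-3u^n_{xx}$ cancel. Setting $y=0$ and letting $n\to\infty$ gives the last claim.
\end{proof}

\section{Global well--posedness}\label{sec:gwp}

Fix $\delta>0$; constants may depend on it. In the next two results $T\le1$, $h$ is extended by zero outside $[0,T]$, and
\begin{equation}\label{hsmall}
\|h\|_{\cH}+\|h\|_{L^2_tH^\delta_x}\le\gamma.
\end{equation}
For $\ka>0$ we will use the forward parabolic operator
$$\mathcal L_\ka=\D_t+4\D_x^3+12\ka^2\D_x-12\ka\D_x^2.$$
If $\mathcal L_\ka w=\D_x^2G_1+\D_xG_2$ on $\R\times(0,T)$, then
\begin{equation}\label{energy}
\ka\|w\|_2+\ka^{\frac12}\sup_t\|w\|_{\dot H^{-1}}\les\ka^{\frac12}\|w(0)\|_{\dot H^{-1}}+\|G_1\|_2+\ka^{\frac13}\|G_2\|_{6/5}.
\end{equation}
This is the energy inequality for $v=\D_x^{-1}w$, combined with $\|v\|_6\les\|v\|_{L^\infty_tL^2_x}^{2/3}\|v_x\|_2^{1/3}$.

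\begin{lemma}\label{lem:ell}
Let $\ell_\ka$ solve $\mathcal L_\ka\ell_\ka=12\ka h_x-12h_{xx}$ and vanish for $t\le0$. Then
$$\int_1^\infty\Big(\ka^{-1}\|\ka\ell_\ka-h\|_2^2+\|\ell_\ka(T)\|_{\dot H^{-1}}^2\Big)d\ka\les\gamma^2.$$
\end{lemma}
\begin{proof}
Write $\tau-\xi^3=-3\xi\lambda^2$, where $\lambda$ is positive or purely imaginary. Then $\|h\|_\cH^2\approx\int|\lambda/\xi||\wh h|^2$. The symbol of $\mathcal L_\ka$ is $3i\xi\Delta$, where $\Delta=(2\ka-i\xi)^2-\lambda^2$. Hence $\ka\ell_\ka-h$ is obtained from $h$ by the multiplier
$$q=\frac{4\ka(\ka-i\xi)}\Delta-1=\frac{\xi^2+\lambda^2}\Delta.$$
Let $\varrho=|\xi|+|\lambda|$. For $\ka\ge2\varrho$ we have $|q|\les\varrho^2/\ka^2$. For all $\ka$, the factorization of $\Delta$ and the bound $|\Delta|\ge4\ka|\xi|$ give $|q|\les1+\ka\big|2\ka-|\lambda|+i\xi\big|^{-1}$. Therefore
$$\int_1^\infty|q|^2\frac{d\ka}\ka\les\log(2+\varrho)+\frac\varrho{|\xi|}\les\la\xi\ra^{2\delta}+\frac{|\lambda|}{|\xi|},$$
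which bounds the first term.

For the second term, fix $\xi\neq0$. We have $\ell_\ka(\wh\xi,T)=12i\xi(\ka-i\xi)\Phi(z)$, where $z=3i\xi(2\ka-i\xi)^2$ and $\Phi$ is the Laplace transform of $k(t)=e^{it\xi^3}h(\wh\xi,T-t)$. The function $z^{1/4}\Phi(z)$ lies in the Hardy space $H^2(\operatorname{Re}z>0)$, with norm $\approx\|k\|_{\dot H^{1/4}}$.

As $\ka$ varies, $z$ traces an arc of a parabola in $\operatorname{Re}z>0$. Its length inside any disc is at most a universal multiple of the radius. By Carleson's embedding theorem \cite[Chapter II]{G}, $H^2$ embeds into $L^2$ of this arc with a universal constant. Since $|\ka-i\xi|^2\les|\xi|^{-3/2}|z|^{1/2}|dz/d\ka|$, we get
$$\int_1^\infty|\xi|^{-2}|\ell_\ka(\wh\xi,T)|^2d\ka\les|\xi|^{-\frac32}\|k\|_{\dot H^{1/4}}^2.$$
The integral of the right hand side in $\xi$ is $\approx\|h\|_\cH^2$.
\end{proof}

The following a priori estimate is the main step.

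\begin{prop}\label{prop:apriori}
There are $\eps_1>0$ and $C_1\ge1$ with the following property. Let $0<\gamma\le\eps\le\eps_1$ and $K\ge1$. Let $u$ be a regular solution on $[0,T]$ such that \eqref{hsmall} holds and
$$\sup_{0\le t\le T}\|u(t)\|_{(K)}\le\eps,\qquad\int_K^\infty e(\ka;g)\,d\ka\le\gamma^2.$$
Then $\|u(T)\|_{(K)}\le C_1\gamma$.
\end{prop}
\begin{proof}
Unless $U$ is indicated, functions are evaluated at $y=0$, and norms and integrals are over $\R\times(0,T)$.

\noindent\textsc{Step 1:} The choice of the parameters $\ka$.

By Lemma~\ref{lem:ell} and averaging, there is $\ka_0\in[K,2K]$ such that
\begin{equation}\label{data}
K\sum_{\ka\in\ka_0+K\mathbb N_0}\Big(e(\ka;g)+\ka^{-1}\|\ka\ell_\ka-h\|_2^2+\|\ell_\ka(T)\|_{\dot H^{-1}}^2\Big)\les\gamma^2.
\end{equation}
To keep all sums finite we work with $\Sigma=(\ka_0+K\mathbb N_0)\cap[0,\Lambda]$ for large $\Lambda$. No constant will depend on $\Lambda$. We write $\sum'a=\sum_{\ka\in\Sigma}\frac K\ka a(\ka)$. Note that $\sum'\ka^{-c}\le\sum'(K/\ka)^c\les1$ for each $c>0$.

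Let $h_\ka$ be the approximation of $h$ given by Lemma~\ref{lem:approx}, with exponent $\theta$. For $\ka\in\Sigma$ define
$$\mu_{\pm\ka}=m_{\pm\ka}\mp\frac{h_\ka}{2\ka},\qquad\alpha_\pm=\ka\|\mu_{\pm\ka}\|_2,\qquad\beta_\pm=\ka^{\frac13}\|\mu_{\pm\ka}\|_3,$$
$$\nu=\|r_\ka\mu_\ka\|_2+\|r_\ka\mu_{-\ka}\|_2,\qquad F_\pm=\Sp\alpha_\pm^2,\qquad F=F_++F_-.$$
Thus $F_+$ measures the incoming flux and $F_-$ the outgoing flux. We have $|h_\ka|/\ka\les\gamma\le\eps K$, and the $m_\ka$ are uniformly bounded by Lemma~\ref{lem:exist}. So for large $\Lambda$, Proposition~\ref{prop:qs} allows us to apply Lemma~\ref{lem:point} at every $(x,t)$. Integrating its conclusions, we get
\begin{equation}\label{cubic}
\max_\Sigma\beta_\pm^3+\Sp\beta_\pm^3\les\eps F_\pm,\qquad\Sp\nu^2\les\eps^2F.
\end{equation}

\noindent\textsc{Step 2:} The flux identity.

We claim that
\begin{equation}\label{sumflux}
K\sum_{\ka\in\Sigma}\|m_{\pm\ka}(T)\|_{L^2(U)}^2\pm12F_\pm=O\big(\gamma^2+\gamma F_\pm^{\frac12}+\eps F_\pm\big).
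\end{equation}
The two signs are treated identically, so we take the upper one. The integrand in \eqref{flux} equals
$$6\ka\mu_\ka^2+2m_\ka^3+3m_\ka(h_\ka-h)+3h_\ka\mu_\ka.$$
We multiply \eqref{flux} by $\ka$ and apply $\sum'$. The right hand side is $O(\gamma^2)$ by \eqref{data}, and the first term above gives $12F_+$. We have
$$\ka\|m_\ka\|_3^3\les\beta_+^3+\gamma^3\ka^{-1},\qquad\ka\|m_\ka\|_2\les\alpha_++\gamma.$$
So the second and third terms are acceptable by \eqref{cubic} and Lemma~\ref{lem:approx}.

For the last term, the Cauchy--Schwarz inequality would lose a logarithm. Instead we test \eqref{bdry}, with a parameter $k\in\Sigma$, against $-\D_x^{-1}h_\ka$. Since $12k^2m_k-6kh=12k^2\mu_k+6k(h_k-h)$, the result is
$$12k^2\iint h_\ka\mu_k+O\big(\gamma^2k^{1-\theta}+\gamma\ka^{\frac1{10}}\sigma(k)\big),\qquad\sigma=\gamma+\alpha_++\alpha_+^2+\beta_+^3.$$
It does not depend on $k$. Comparing $k=\ka$ with $k=\ka_0$ gives
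$$\ka\Big|\iint h_\ka\mu_\ka\Big|\les\frac K\ka\gamma\,\alpha_+(\ka_0)+\gamma^2\ka^{-\theta}+\gamma\ka^{-\frac9{10}}\big(\sigma(\ka)+\sigma(\ka_0)\big).$$
We apply $\sum'$ and use $\alpha_+(\ka_0)^2\le2F_+$ and \eqref{cubic}. The total is $\les\gamma^2+\gamma F_+^{1/2}+\gamma F_+$, which proves \eqref{sumflux}.

For small $\eps_1$, the upper sign in \eqref{sumflux} gives
\begin{equation}\label{in}
K\sum_{\ka\in\Sigma}\|m_\ka(T)\|_{L^2(U)}^2+F_+\les\gamma^2.
\end{equation}

\noindent\textsc{Step 3:} The outgoing flux.

We subtract the expressions \eqref{bdry} for $\ka$ and $-\ka$, and use
$$m_\ka+m_{-\ka}=2m_\ka-r_\ka=\mu_\ka+\mu_{-\ka}.$$
We find that $w=r_\ka-\ell_\ka$ satisfies $w(0)=r_\ka(0)$ and $\mathcal L_\ka w=\D_x^2G_1+\D_xG_2$, where
\begin{align*}
G_1&=-24\ka\mu_\ka+12(h-h_\ka)-6r_\ka(\mu_\ka+\mu_{-\ka}),\\
G_2&=-12\ka(m_\ka^2+m_{-\ka}^2)-4r_\ka(m_\ka^2+m_\ka m_{-\ka}+m_{-\ka}^2)+6hr_\ka.
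\end{align*}
The only source term that is linear in $\mu_{\pm\ka}$ and carries no small factor is the incoming one, $\ka\mu_\ka$. We have
$$\|G_1\|_2\les\alpha_++\gamma\ka^{-\theta}+\nu.$$

Put $\mu=|\mu_\ka|+|\mu_{-\ka}|$, $\alpha=\alpha_++\alpha_-$ and $\beta=\beta_++\beta_-$. Since $|r_\ka|\le\mu+|h_\ka|/\ka$ and $|h_\ka|\les\ka$,
$$|G_2|\les\ka\mu^2+|r_\ka|\mu^2+\ka^{-1}h_\ka^2+|h-h_\ka||r_\ka|+|h_\ka||r_\ka|.$$
We estimate each term in $L^{6/5}$ as a product of an $L^2$ and an $L^3$ function. We place $h-h_\ka$ in $L^2$, and in the last term we place $h_\ka$ in $L^3$. This gives
$$\ka^{\frac13}\|G_2\|_{6/5}\les\beta(\alpha+\nu)+\gamma\ka^{-\theta}(\alpha+\beta+\gamma).$$
The outgoing part is recovered from $w$ by
$$\ka\mu_{-\ka}=\ka\mu_\ka-\ka w-(\ka\ell_\ka-h)-(h-h_\ka).$$
We now square \eqref{energy}, apply $\sum'$, and use \eqref{data}, \eqref{cubic} and \eqref{in}. The result is
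\begin{equation}\label{out}
F+K\sum_{\ka\in\Sigma}\sup_t\|r_\ka-\ell_\ka\|_{\dot H^{-1}}^2\les\gamma^2+\eps^2F+F^{\frac53}.
\end{equation}

The same proof gives \eqref{out} with all norms restricted to $0<t<T'$, for any $T'\le T$ and with $\Sigma$ and $h_\ka$ unchanged. The restricted $F$ is continuous in $T'$ and vanishes at $T'=0$. For small $\eps_1$, a continuity argument shows that the left hand side of \eqref{out} is $O(\gamma^2)$.

\noindent\textsc{Step 4:} Conclusion.

Since $F_-\les\gamma^2$, the lower sign in \eqref{sumflux} gives $K\sum_\Sigma\|m_{-\ka}(T)\|_{L^2(U)}^2\les\gamma^2$. Together with \eqref{data}, \eqref{in} and \eqref{out}, this yields $K\sum_\Sigma e(\ka;u(T))\les\gamma^2$. We let $\Lambda\to\infty$ and apply Lemma~\ref{lem:coer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
By \eqref{cHL2}, in all cases $h\in L^2_{loc}H^\delta_x$ for some $\delta>0$. Since $T^*$ does not depend on $s$, we may take $s=-\frac12$. Suppose $T^*<\infty$. Fix $\eps<\min(\eps_1,\eps_0(-\frac12))$ and let $\gamma=\eps/(2C_1)$.

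Move the origin of time so close to $T^*$ that $T^*\le1$ and \eqref{hsmall} holds for $\chi_{[0,T]}h$ for all $T\le T^*$. By Theorem~\ref{thm:local} i), the new initial datum, still called $g$, lies in $\Hc(U)$.

Let $u_n$ be the regular solution with data $(P_{\le n}g,P_{\le n}h)$. These boundary data also satisfy \eqref{hsmall}. The set $\{P_{\le n}g\}$ is precompact in $\Hc$. By Lemma~\ref{lem:tail}, there is $K\ge1$ such that
$$\|P_{\le n}g\|_{(K)}\le\frac\eps2,\qquad\int_K^\infty e(\ka;P_{\le n}g)\,d\ka\le\gamma^2\qquad\text{for all }n.$$

Fix $T<T^*$. For large $n$, $u_n$ exists on $[0,T]$, and $u_n\to u$ in $C^0_tH^{-\frac12,0}$. By Proposition~\ref{prop:apriori}, if $\|u_n\|_{(K)}\le\eps$ on $[0,t]$, then $\|u_n(t)\|_{(K)}\le\eps/2$. By continuity the latter bound holds on all of $[0,T]$. Hence $\|u(t)\|_{(K)}\le\eps/2$ for all $t<T^*$, which contradicts \eqref{blow}.
\end{proof}

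\section{Appendix}

We prove here the two elementary lemmas used in Section~\ref{sec:gwp}.

\begin{lemma}\label{lem:approx}
Assume \eqref{hsmall}, and let $\theta=\min(\delta,\frac14)/50$. For each $\ka\ge1$ there is a real smooth function $h_\ka$, compactly supported in $0<t<T$ and with $x$--frequencies in a compact subset of $\R\setminus\{0\}$, such that $\|h-h_\ka\|_2\les\gamma\ka^{-\theta}$ and
$$\|h_\ka\|_\infty+\|\D_xh_\ka\|_\infty+\|h_\ka\|_{L^2_tH^2_x}+\|\D_x^{-1}\D_th_\ka\|_2\les\gamma\ka^{\frac1{10}}.$$
\end{lemma}
\begin{proof}
Let $R=\ka^{1/50}$, and restrict $h$ to $R^{-1}\le|\xi|\le R$. By \eqref{cHL2}, the error in $L^2$ is $\les\gamma(R^{-3/4}+R^{-\delta})$. The restricted function has norm $\les\gamma R^{3/4}$ in $H^{1/4}_tL^2_x\subset L^4_tL^2_x$. Mollify it in $t$ at the scale $R^{-4}$, and cut it off smoothly at the same scale near $t=0$ and $t=T$. The additional error is $\les\gamma R^{3/4}R^{-1}$. By Bernstein's inequality, the listed norms are $\les\gamma R^5$.
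\end{proof}

\begin{lemma}\label{lem:point}
Let $\ka_0\in[K,2K]$ and $\Sigma=(\ka_0+K\mathbb N_0)\cap[0,\Lambda]$. Suppose that real numbers $p_\ka=\ka+m_\ka$, $\ka\in\R$, satisfy \eqref{qs} for all triples as in Proposition~\ref{prop:qs}, with $\eps$ small. Let $|\mu_\ka-m_\ka|\les\eps K$ for $\ka\in\pm\Sigma$, and assume $\Lambda\gg K+\eps^{-1}\max|\mu_\ka|$. Put $r_\ka=m_\ka-m_{-\ka}$ and $f_\pm=K\sum_\Sigma\ka\mu_{\pm\ka}^2$. Then
\begin{gather*}
\max_\Sigma\ka|\mu_{\pm\ka}|^3+K\sum_\Sigma|\mu_{\pm\ka}|^3\les\eps f_\pm,\\
K\sum_\Sigma\ka^{-1}r_\ka^2\,\mu_{\pm\ka}^2\les\eps^2(f_++f_-).
\end{gather*}
\end{lemma}
\begin{proof}
Let $\ka\in\Sigma$ and $A=|\mu_\ka|$. We claim that
\begin{equation}\label{lower}
f_+\ges A^2\,\frac A\eps\Big(\ka+\frac A\eps\Big).
\end{equation}
If $A\les\eps K$, this follows from $f_+\ge K\ka A^2$. Otherwise, \eqref{qs} with equal gaps gives
$$A\les|\mu_{\ka+d}|+|\mu_{\ka+2d}|+\eps|d|$$
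for $d\ne0$ with $\ka+d,\ka+2d\in\Sigma$. We take $d\in K\mathbb Z$ with $cA/\eps\le|d|\le2cA/\eps$, where $c$ is small enough to absorb the last term. We choose $d>0$ if $\ka\le\Lambda/2$, and $d<0$ otherwise. Then both points lie in $\Sigma$ and have size $\approx\ka+A/\eps$. Summing over the $\approx A/(\eps K)$ values of $d$ proves \eqref{lower}. The same argument applies to $\mu_{-\ka}$. Hence
\begin{equation}\label{lower2}
\ka|\mu_{\pm\ka}|^3\les\eps f_\pm,\qquad|\mu_{\pm\ka}|^4\les\eps^2f_\pm.
\end{equation}

Let $A_\pm=\max_\Sigma|\mu_{\pm\ka}|$. In $K\sum|\mu_{\pm\ka}|^3$, the terms with $\ka\ge A_\pm/\eps$ contribute at most $\eps f_\pm$. The others contribute at most $A_\pm^4/\eps\les\eps f_\pm$. This proves the first estimate.

For the second, let $A_*=\max(A_+,A_-)$ and $\ka_*=A_*/\eps$. If $\ka\in\Sigma$ and $\ka\ge\ka_*$, then $|r_\ka|\les\eps\ka$, so these terms are acceptable.

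Let $\ka\in\Sigma$ with $\ka<\ka_*$, and pick $\ka^*\in\Sigma\cap[2\ka_*,3\ka_*]$. Consider the slope
$$D(k)=\frac{p_k-p_{-k}}{2k}=1+\frac{r_k}{2k}.$$
If $k\ge K$ and $2k\le k'\le4k$, then \eqref{qs} for the triples $(-k',-k,k)$ and $(-k,k,k')$ gives $D(k')=(1+O(\eps))D(k)$. Since $D(\ka^*)=1+O(\eps)$, iteration yields $|\log D(\ka)|\les\eps\log(\ka^*/\ka)$. Hence $|D(\ka)-1|\les\eps(\ka_*/\ka)^{1/2}$, that is, $r_\ka^2\les A_*^2\ka/\ka_*$. There are at most $\ka_*/K$ such terms. They contribute $\les A_*^4\les\eps^2(f_++f_-)$ by \eqref{lower2}.
\end{proof}

\end{document}
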